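\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\En}{\mathbf E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Mab}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
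\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Extremal metrics on resolutions]{Extremal K\"ahler metrics on resolutions of orbifold and log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact extremal K\"ahler orbifold has a resolution carrying extremal K\"ahler metrics, whatever its isotropy groups and whatever the codimension and depth of its singular set. The same holds for every compact K\"ahler space with locally algebraic klt singularities and coercive Mabuchi energy. The main step is a resolution algorithm, driven by the normalized volume, which extracts one divisor at a time and produces only klt spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

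Calabi \cite{Ca} proposed to look, in each K\"ahler class of a compact complex manifold, for the metrics whose scalar curvature has least $L^2$ norm. These \emph{extremal} metrics are the ones whose scalar curvature has holomorphic gradient, and they include the constant scalar curvature K\"ahler (cscK) metrics. Their existence is now known to be equivalent to the coercivity of the Mabuchi energy modulo automorphisms \cite{BDL,CC,He}.

One way to produce examples is to blow up or resolve a space that already has such a metric. Arezzo and Pacard \cite{AP} treated smooth points, as well as isolated quotient singularities having a scalar-flat ALE resolution; see \cite{APS} for extremal metrics. Apostolov and Rollin \cite{AR} constructed ALE models for the cyclic singularities of type $\mathcal I$. Seyyedali and Sz\'ekelyhidi \cite{SS} blew up submanifolds of codimension greater than $2$. Najafpour \cite{Na} then obtained cscK metrics on resolutions of cscK orbifolds without holomorphic vector fields, provided that the singularities have depth one, type $\mathcal I$ and codimension greater than $2$. All these papers use gluing. The most general result so far, due to Boucksom, Jonsson and Trusiani, is variational and allows Kawamata log terminal (klt) singularities. In the unweighted case it gives the following.

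\begin{thmx}[\cite{BJT}]\label{A}
Let $(X,\omega_X)$ be a compact klt K\"ahler space, and $T$ a compact torus of reduced automorphisms preserving $\omega_X$. Let $\pi:Y\to X$ be a $T$-equivariant resolution \emph{of Fano type}, with a $T$-invariant K\"ahler form $\omega_Y$. If the relative Mabuchi energy of $\omega_X$ is coercive modulo $T_\bC$, then so is that of $\pi^*\omega_X+\varepsilon\omega_Y$ for small $\varepsilon>0$.
\end{thmx}

In the projective case, Fano type means that $-(K_Y+B)$ is $\pi$-ample for some klt pair $(Y,B)$. Whether such a resolution always exists is left open in \cite{BJT}, and the approximation results of Sz\'ekelyhidi \cite{Sz2} and Pan--T\^o \cite{PT} need a hypothesis of the same kind. Liu \cite{Liu} has recently constructed singular cscK metrics on polarized klt varieties without it, but his approximating metrics on the resolution solve a twisted equation. In a different direction, Sj\"ostr\"om Dyrefelt \cite{SD} finds cscK metrics on birational models obtained from Lefschetz pencils.

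In this paper we show that no hypothesis on the existence of a special resolution is needed. A complex space is \emph{locally algebraic} if each of its germs is isomorphic to a germ of an algebraic variety. Projective varieties and orbifolds are locally algebraic.

\begin{thmx}[Theorem \ref{main}]\label{B}
Let $(X,\omega_X)$ be a compact, locally algebraic, klt K\"ahler space, and $T$ a compact torus of reduced automorphisms preserving $\omega_X$. Suppose that the relative Mabuchi energy is coercive modulo $T_\bC$. Then there are a resolution $\pi:\widehat X\to X$, which is an isomorphism over the smooth locus, and effective exceptional $\bQ$-divisors $E_1,\dots,E_l$ such that
$$\pi^*[\omega_X]-\varepsilon_1[E_1]-\dots-\varepsilon_l[E_l]$$
contains an extremal metric whenever $1\gg\varepsilon_1\gg\dots\gg\varepsilon_l>0$. If $T$ is trivial, this metric is cscK.
\end{thmx}

The notation means that each $\varepsilon_i$ is small enough in terms of the preceding ones. For orbifolds we remove all four restrictions of \cite{Na}.

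\begin{corox}\label{C}
Let $X$ be a compact complex space with quotient singularities, and $\omega_X$ an extremal orbifold K\"ahler metric. Then $X$ has a resolution with extremal metrics in classes as in Theorem \ref{B}. If $X$ has no nonzero holomorphic vector field, these metrics are cscK.
\end{corox}

We call a projective bimeromorphic morphism $X'\to X$ between klt spaces an \emph{elementary extraction} if its exceptional locus is a prime divisor $E$, and $-E$ is $\bQ$-Cartier and relatively ample. Adapting the compactness argument of \cite{BJT}, we show that coercivity passes from $X$ to $X'$, even when $X'$ is singular. The main new ingredient is then a statement in birational geometry.

\begin{thmx}\label{D}
Every compact, locally algebraic klt space $X$ has a resolution
$$\widehat X=X_l\to X_{l-1}\to\dots\to X_0=X$$
by elementary extractions. It is an isomorphism over the smooth locus of $X$, and $\Aut^0(X)$ lifts to every $X_i$.
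\end{thmx}

For terminal threefold singularities, resolutions by divisorial contractions were obtained by J.~A.~Chen \cite{JC}, using their classification. The usual resolution algorithms do not preserve the klt condition. We use instead C.~Li's local volume \cite{Li} as the first invariant, and the filtration of its minimizing valuation as a first guess for the centre. This does not suffice. For instance, $uv=z^2+f(t_1,\dots,t_m)$ has the same local volume for all $f$ of order at least $5$. We therefore lower the weights of the ``flat'' variables $t_i$ as far as possible, by the lexicographic procedure of Abramovich--Temkin--W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}.

Theorem \ref{B} applies to K\"ahler--Einstein $\bQ$-Fano varieties, whose Mabuchi energy is coercive modulo a maximal torus \cite{Li2}. It gives smooth canonical metrics in classes tending to the given one, as sought in \cite{Sz2}, but we do not prove the uniform estimates also required there. On the singular intermediate spaces $X_i$ we prove only coercivity. Local algebraicity is assumed because the results on local volumes that we quote concern algebraic germs.

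Section \ref{s2} establishes a normal form for weighted filtrations. In \S\ref{s3} we attach an invariant and a centre to each klt singularity, and in \S\ref{s4} we prove Theorem \ref{D}. Section \ref{s5} recalls the variational theory of extremal metrics. In \S\ref{s6} we prove that extremal orbifolds have coercive Mabuchi energy. In \S\ref{s7} we carry coercivity through an elementary extraction and conclude. All spaces are connected.

\section{Weighted filtrations and their normal forms}\label{s2}

Let $R$ be a complete Noetherian local $\bC$-algebra with residue field $\bC$. If generators of its maximal ideal are given real weights $\ge0$, the ideals $F^\lambda$ generated by the monomials of weight at least $\lambda$ form a \emph{weighted filtration}. The weight of a power series is the least weight of its terms. A germ of a function on an algebraic variety is \emph{Nash} if it is regular on an \'etale neighbourhood.

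\begin{definition}
A \emph{frame} $(t,y,w)$ of $R$ consists of a regular sequence $t=(t_1,\dots,t_m)$, finitely many elements $y_j\in R$ generating the maximal ideal of $R/(t)$, and weights $w_j>0$. Its \emph{fibre cone} is the associated graded ring
$$H=\gr(R/(t))=\bC[y]/(h_a),$$
where $h_a$ is homogeneous of degree $d_a$. \emph{Equations} of the frame are series $g_a\in\bC[[t,y]]$ which vanish in $R$ and are such that $g_a(0,y)-h_a$ has weight $>d_a$.
\end{definition}

Fix a set $\cB$ of monomials in $y$ forming a basis of $H$. Since $t$ is a regular sequence, each element of $R$ has a unique \emph{expansion} $\sum c_{\gamma,b}\,t^\gamma b$ with $b\in\cB$ and $c_{\gamma,b}\in\bC$. For $\nu\in\mathbb R^m_{\ge0}$, let $F_\nu$ be the filtration with weights $(\nu,w)$. Let $L^\lambda_\nu\subset F^\lambda_\nu$ be the space of elements whose expansion has weight $\ge\lambda$. We call $\nu$ \emph{admissible} if $L_\nu^\lambda=F_\nu^\lambda$ for all $\lambda$. When all $\nu_i>0$, the codimensions of the $L_\nu^\lambda$ are finite and are determined by the series
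\begin{equation}\label{hilb}
\Hilb_H(q)\prod_i(1-q^{\nu_i})^{-1}.
\end{equation}

\begin{lemma}\label{adm}
\begin{enumerate}
\item $\nu$ is admissible if and only if there are equations $g_a$ of $(\nu,w)$-weight $\ge d_a$. In this case $\gr_{F_\nu}R$ is free over $\gr_\nu\bC[[t]]$ with basis $\cB$, and it is defined by the parts $\bar g_a$ of weight $d_a$.
\item The set of admissible vectors is closed, and stable under increasing the entries. If admissible vectors $\nu'$ decrease to $\nu$, then $F_\nu^\lambda=\bigcap F_{\nu'}^\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtracting from $h_a$ the expansion of $h_a(y)$ gives equations $g_a^\circ$. They have weight $\ge d_a$ if $\nu$ is admissible. Conversely, let the $g_a$ have weight $\ge d_a$. Write a monomial in $y$ homogeneously as $\sum c_bb+\sum p_ah_a$, and replace $h_a$ by $h_a-g_a$. This does not lower the weight, and every new term is divisible by some $t_i$ or has greater $w$-weight. Iterating, we converge to the expansion, so $F^\lambda_\nu\subset L^\lambda_\nu$. Freeness follows. The algebra defined by the $\bar g_a$ is spanned by $\cB$ by Nakayama's lemma, and it surjects onto $\gr_{F_\nu}R$, so they are equal. Part (2) follows because admissibility is tested on the fixed series $g_a^\circ$, and the intersection formula is clear for $L_\nu$.
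\end{proof}

For $\delta>0$ consider the map
$$J_\delta:\bigoplus_jH_{w_j-\delta}\to\bigoplus_aH_{d_a-\delta},\qquad (q_j)\mapsto\Big(\sum_jq_j\,\partial h_a/\partial y_j\Big)_a .$$
Its kernel is the space of derivations of $H$ of degree $-\delta$.

\begin{definition}
The equations $g_a=\sum_\beta c_{a\beta}(t)y^\beta$ are \emph{normal} if, for each $\delta>0$, the map $J_\delta$ is injective and
$$\Big(\sum_{\beta\cdot w=d_a-\delta}c_{a\beta}(t)y^\beta\Big)_a\in\Sigma_\delta[[t]]$$
for some subspace $\Sigma_\delta\subset\bigoplus_a\bC[y]_{d_a-\delta}$ mapping isomorphically onto a complement of the image of $J_\delta$. Their \emph{coefficient data} is the finite set $\cC$ of pairs $(c_{a\beta},\,d_a-\beta\cdot w)$ with $\beta\cdot w<d_a$.
\end{definition}

The next lemma plays the role of the Tschirnhaus transformation.

\begin{lemma}\label{normal}
If $H$ has no nonzero derivation of negative degree, then normal equations exist after changing $y$ modulo $(t)$. If $R$ is the completion of an algebraic germ and $t,y$ are Nash, the new $y$ and the equations can be taken Nash.
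\end{lemma}

\begin{proof}
Choose the $\Sigma_\delta$, and any equations (Nash in the second case). Consider the series $(g_a+\sum_br_{ab}g_b)(t,y+q)$, where $q_j,r_{ab}\in\bC[y]$ have only terms of weight $<w_j$ and $<d_a-d_b$ respectively. Their parts of $w$-weight $d_a-\delta$, taken modulo $\Sigma_\delta$ for all $\delta>0$, define a map $\Psi(t,q,r)$ between finite dimensional spaces, with $\Psi(0)=0$. Its differential in $(q,r)$ at $0$ is block triangular for the grading by $\delta$. The diagonal blocks
$$(q,r)\mapsto\Big(\sum_jq_j\,\partial h_a/\partial y_j+\sum_br_{ab}h_b\Big)_a\bmod\Sigma_\delta$$
are surjective. The formal or Nash implicit function theorem gives $q(t),r(t)$ vanishing at $t=0$ with $\Psi=0$. The substitution $y\mapsto y+q$ is invertible and is the identity modulo $(t)$.
\end{proof}

Normality is preserved by substitutions in the variables $t$. Its use is that a normal $y$ is the best choice for all $\nu$ at once.

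\begin{lemma}\label{key}
Let $(t,y,w)$ have normal equations with coefficient data $\cC$. Let $\tilde y\equiv y$ modulo $(t)$, and suppose that $\nu$ is admissible for $(t,\tilde y,w)$, with filtration $\tilde F_\nu$. Then $c$ has $\nu$-weight $\ge d$ for all $(c,d)\in\cC$. Moreover $\nu$ is admissible for $(t,y,w)$, and $F_\nu=\tilde F_\nu$.
\end{lemma}

\begin{proof}
Expand $y_j=\tilde y_j+\sum_bq_{jb}(t)\,b(\tilde y)$, where $q_{jb}(0)=0$. Put $\nu^\theta=\nu+\theta\one$, with $\one=(1,\dots,1)$. Consider the following finitely many conditions on $\nu^\theta$-weights: $q_{jb}$ has weight $\ge w_j-w(b)$ whenever $w(b)<w_j$, and $c$ has weight $\ge d$ for $(c,d)\in\cC$. They hold for large $\theta$. Let $\theta\ge0$ be the least value for which they hold.

Suppose $\theta>0$, so that one of the conditions is an equality. By Lemma \ref{adm} the graded ring of $\tilde F_{\nu^\theta}$ is $H[t]$. In it, the class of $y_j$ in degree $w_j$ is $\tilde y_j+\bar q_j$, where $\bar q_j\in H_{<w_j}[t]$ has no constant term in $t$. The part of $g_a$ of weight $d_a$ is $h_a+\sigma_a$, where $\sigma\in(\bigoplus_\delta\Sigma_\delta)[t]$ has no constant term in $t$. By the equality, $(\bar q,\sigma)\ne0$. Let $(\bar q^{(e)},\sigma^{(e)})$ be its nonzero part of lowest degree $e\ge1$ in $t$. The part of degree $e$ in $t$ of the relations $(h_a+\sigma_a)(t,\tilde y+\bar q)=0$ reads
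$$J(\bar q^{(e)})+\sigma^{(e)}=0\quad\text{in }\bigoplus_aH[t],\qquad J=\bigoplus_\delta J_\delta .$$
By normality $\bar q^{(e)}=0$ and $\sigma^{(e)}=0$, a contradiction.

So the conditions hold for all $\theta\ge0$, and $\nu$ is admissible for $(t,y,w)$. For $\theta>0$ we have $F^\lambda_{\nu^\theta}\subset\tilde F^\lambda_{\nu^\theta}$, and the codimensions agree by \eqref{hilb}. These ideals are therefore equal. Let $\theta\to0$.
\end{proof}

We also need the construction of \cite{ATW,McQ} with real weights and parameters, so we include its proof. Let $S$ be a smooth germ. Let $\cC$ be a finite set of pairs $(c,d)$, where $d>0$ and $c$ is a Nash function on $S\times\bC^m$ vanishing at the origin. A \emph{weighting} at a point $p$ is a system of formal coordinates at $p$ on the fibre $\bC^m$ through $p$, with weights $\nu_1\ge\dots\ge\nu_m\ge0$. It is \emph{permissible} if each $c$ has weight $\ge d$ on that fibre.

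\begin{lemma}\label{lex}
\begin{enumerate}
\item The permissible weightings at the origin have a lexicographically least weight vector $\nu$. It is attained in Nash coordinates $x$, and all weightings attaining it define the same filtration.
\item At points $p$ near the origin, every permissible weight vector is lexicographically $\ge\nu$. If $S$ is a point, equality is possible exactly when $x_i(p)=0$ for all $i$ with $\nu_i>0$. It is then attained by the coordinates $x-x(p)$.
\item If $S$ is a point, $(x,\nu)$ is also a least weighting for the set $\bar\cC$ obtained by replacing each $c$ by its part $\bar c$ of weight $d$.
\item If $m$ is fixed and the numbers $d$ lie in a fixed finite set, there is no infinite strictly increasing sequence of such vectors $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$. If every $c$ vanishes on the central fibre, take $\nu=0$. Otherwise let $\nu_1=\max d/\ord_0c$, with orders taken along the fibre. Choose $(c,d)$ attaining the maximum, and put $e=\ord_0c$. Choose a derivative $x_1=\partial^\gamma c$ along the fibres, with $|\gamma|=e-1$, which has order one. Complete it to fibre coordinates $(x_1,x')$.

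Near the origin $\ord_pc\le e$, so a permissible weighting at $p$ has top weight $\ge\nu_1$. Suppose that equality holds. A derivative lowers weights by at most $\nu_1$, so $x_1$ has weight $\ge\nu_1$. Hence $x_1(p)=0$. Without changing the filtration, we may take $x_1$ as first coordinate and, subtracting multiples of $x_1$, take the others to be functions of $x'$. Such a weighting is permissible exactly when its restriction to $\{x_1=0\}$ is permissible for
$$\cC'=\big\{(\partial_{x_1}^jc|_{x_1=0},\ d-j\nu_1):(c,d)\in\cC,\ j\nu_1<d\big\}.$$
At the origin the constant weights $\nu_1$ are permissible for $\cC$, and hence for $\cC'$. So the least weights for $\cC'$ are $\le\nu_1$, and (1) and (2) follow by induction.

For (4), the possible values $d/e$ and $0$ of $\nu_1$ contain no infinite increasing sequence. Once $\nu_1$ is fixed, the numbers $d-j\nu_1$ lie in a finite set.

For (3), take the derivative $\partial^\gamma$ in the coordinates of a least weighting. The terms of degree $e$ of the chosen $c$ involve only variables of weight $\nu_1$, so they occur in $\bar c$. Thus $\bar\cC$ has the same $\nu_1$, and $\partial^\gamma\bar c$ is the initial form of $\partial^\gamma c$. With these two functions as first coordinates we have $(\bar\cC)'=\overline{\cC'}$, and induction applies.
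\end{proof}

\section{Log terminal singularities and their canonical centres}\label{s3}

Let $x$ be a point of an $n$-dimensional klt variety $U$. The normalized volume of a valuation $v$ centred at $x$ is $A_U(v)^n\operatorname{vol}(v)$, where $A_U$ is the log discrepancy \cite{Li}. Its infimum is the \emph{local volume} $\hvol(U,x)>0$. A \emph{K-semistable cone} is a positively $\mathbb R$-graded klt affine variety whose grading valuation attains the infimum at the vertex. A \emph{klt family} is a flat morphism $\cU\to S$ to a normal variety, with klt fibres and with $K_{\cU/S}$ $\bQ$-Cartier. We use the following known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite{Bl,LX,Xu,XZ1,XZ2} There is a minimizing valuation $v$, unique up to scaling. The ring $\gr_v\cO_{U,x}$ is finitely generated and defines a K-semistable cone with the same local volume. Conversely, a weighted filtration with positive weights whose graded ring is a K-semistable cone is the filtration of a minimizer.
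\item \cite{BL,Xu} Along a section of a klt family, the local volume of the fibres is constructible and lower semicontinuous.
\item \cite{ZC} Suppose that this volume is constant and that the base $S$ is smooth. Then there is a filtration by ideals $\fa_\lambda\subset\cO_\cU$, with $\cO_\cU/\fa_\lambda$ supported on the section and flat over $S$, which restricts on each fibre to the filtration of a minimizer. Its graded algebra is flat and of finite type over $S$.
\item \cite{XZ3} The $n$-dimensional K-semistable cones of volume $\ge\epsilon>0$ are bounded, together with their torus actions. Their volumes form a finite set.
\item \cite{LiuX} $\hvol(U,x)\le n^n$, with equality if and only if $x$ is smooth.
\end{enumerate}
\end{theorem}

The converse in (1) is stated in \cite{LX} for quasi-monomial valuations. It applies because a filtration whose graded ring is a finitely generated $n$-dimensional domain comes from an Abhyankar valuation. It also shows that the volume and the filtration of $v$ depend only on $R=\widehat\cO_{U,x}$.

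We always normalize by $v(\mathfrak m_x)=1$, and we write $G=\gr_vR$. This is compatible with (3), since the jumping numbers are constant by flatness. In a connected family of cones with torus action, the normalized volume is the same function on the Reeb cone of each fibre. So by (4) and uniqueness, the degrees of minimal generators and relations of $G$ lie in a finite set depending only on $n$ and $\epsilon$.

\begin{lemma}\label{split}
We have $G=H[\bar t_1,\dots,\bar t_m]$, where the $\bar t_i$ are independent variables of degree $1$ and $H$ is a graded klt subalgebra with no nonzero derivation of negative degree.
\end{lemma}

\begin{proof}
Let $D\ne0$ be a derivation of $G$ of degree $-\delta<0$. It is locally nilpotent. If it preserved the ideal $G_+$ of the vertex, then $\exp D$ would fix the vertex, and so would preserve the unique minimizer, which is the grading valuation. This is impossible, since $\exp D$ lowers the value of any homogeneous $f$ with $Df\ne0$. Hence $Df=1$ for some $f\in G_\delta$, and $\delta\ge1$.

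If $\delta>1$ and $0\ne u\in G_1$, then $uD$ has negative degree and preserves $G_+$, which we have just excluded. So $\delta=1$, and $G=(\ker D)[f]$ by the slice theorem for locally nilpotent derivations. A derivation of $\ker D$ extends to $G$, so we may repeat the argument until no derivation of negative degree is left.
\end{proof}

A frame $(t,y,w)$ of $R$ is \emph{adapted} if all $w_j\ge1$, the vector $\one$ is admissible, and $F_\one$ is the filtration of $v$. Equivalently, the classes of $t$ and $y$ in degrees $1$ and $w$ generate $G$, and $\bar t$ is a regular sequence. The fibre cone is then $G/(\bar t)$. By Lemmas \ref{split}, \ref{normal} and \ref{key}, there is an adapted Nash frame with normal Nash equations and klt fibre cone.

\begin{definition}
A \emph{relaxation} of $v$ is an adapted frame together with an admissible $\nu\in[0,1]^m$. Its \emph{filtration} is $F_\nu$. Its \emph{type} is the decreasing sequence of length $n$ formed by the $\nu_i$ and $n-m$ further entries equal to $1$.
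\end{definition}

\begin{lemma}\label{indep}
Fix an adapted frame $(t,y,w)$ with normal equations and coefficient data $\cC$. Every relaxation has the same type and filtration as one given by $(t',y,w)$ and $\nu$, where $(t',\nu)$ is a weighting of $\bC[[t]]$ that is permissible for $\cC$. Conversely, every permissible weighting with weights $\le1$ gives a relaxation.
\end{lemma}

\begin{proof}
The converse follows from Lemma \ref{adm}. Consider a relaxation with frame $(\tau,z)$ and vector $\mu=(\mu_1,\dots,\mu_k)$. Counting the $\tau_i$ of weight $1$ among the $z$'s, we may assume that all $\mu_i<1$. By Lemma \ref{adm}, $G=K[\bar\tau]$, where $K$ is the subalgebra generated by $\bar z$.

Write $t=T(\tau,z)$ with power series $T$. The differential of $T(\tau,0)$ at $0$ is the matrix $(\partial\bar t_i/\partial\bar\tau_j)$. It is injective: a nonzero combination of the $\partial/\partial\bar\tau_j$ killing all $\bar t_i$ would induce a nonzero derivation of degree $-1$ of $G/(\bar t)$, contrary to normality. So there are coordinates $t'$ of $\bC[[t]]$ such that, modulo $(z)$,
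$$t'_i\equiv\tau_i\quad(i\le k),\qquad t_i'\equiv0\quad(i>k).$$
Let $\Phi$ be the filtration of the relaxation, and let $\nu=(\mu,1,\dots,1)$. Since $(z)\subset\Phi^1$, we have $t'_i\in\Phi^{\nu_i}$ and $\tau_i\in\Phi^1+(t)$. The second relation shows that $\Phi$ and $v$ induce the same filtration on $R/(t)$. Hence there are $\tilde y_j\in\Phi^{w_j}$ congruent to $y_j$ modulo $(t)$.

For $0<\theta\le1$ put $\mu^\theta=\mu+\theta(\one-\mu)$, with filtration $\Phi_\theta$, and define $\nu^\theta$ likewise. For the frame $(t',\tilde y,w)$ we have
$$\tilde L^\lambda_{\nu^\theta}\subset\tilde F^\lambda_{\nu^\theta}\subset\Phi^\lambda_\theta .$$
For both frames the series \eqref{hilb} equals $\Hilb_G(q)\prod_{i\le k}(1-q)/(1-q^{\mu_i^\theta})$. So the outer spaces have the same finite codimension, and all three agree. Letting $\theta\to0$, we find that $\nu$ is admissible for $(t',\tilde y,w)$, with filtration $\Phi$. Now apply Lemma \ref{key}.
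\end{proof}

By Lemmas \ref{indep} and \ref{lex}(1), there is a lexicographically least type $\iota(x)$, and all relaxations of this type have the same filtration $F_x$. We call $F_x$ the \emph{canonical centre}, and we put
$$\inv(U,x)=\big(\hvol(U,x),\ \iota(x)\big),$$
ordered lexicographically. Both $F_x$ and $\inv$ depend only on $R$. Larger values of $\inv$ are to be thought of as better singularities. By Theorem \ref{known}(4) and Lemma \ref{lex}(4),
\begin{equation}\label{acc}
\text{in dimension $n$ there is no infinite strictly increasing sequence of values of $\inv$.}
\end{equation}

The weights may be irrational. Given finitely many weights, choose a $\bQ$-linear map $\phi$ from their span to $\bQ$, with $\phi(\alpha)/\alpha$ close to $1$ for each positive weight $\alpha$. The weights of monomials form a discrete set. So if $\phi$ is close enough, it preserves the relations $<,=,>$ between the weight of any monomial and the weights of finitely many prescribed ones. We always prescribe the weights of the generators and the degrees $d_a$. After clearing denominators, we call the resulting integer weights a \emph{rounding}.

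\begin{lemma}\label{rees}
Let $(t,y,w)$ be a Nash frame at a point $x$ of a klt variety $U$. Suppose that it has klt fibre cone $H$, and Nash equations of $(\nu,w)$-weight $\ge d_a$. Let $F$ be the filtration with weights $(\nu,w)$ near $x$, let $Z$ be the zero scheme of $F^{>0}$, and let $N=\Spec\gr_F\cO_U$. After replacing $U$ by an \'etale neighbourhood of $x$:
\begin{enumerate}
\item $Z$ is smooth, $N$ is klt and is defined by the $\bar g_a$, and $N\to Z$ is a klt family;
\item if $F'$ is a rounding of $F$, then $B=\Spec\bigoplus_{k\in\mathbb Z}F'^ks^{-k}$ is normal and $\bQ$-Gorenstein, and $\{s=0\}=N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{adm} and finite generation, near $x$ the $t_i$ of weight zero are coordinates on $Z$, and $N$ is defined by the $\bar g_a$. Also $t:N\to\bC^m$ is flat at $x$, with fibre $\Spec H$. So $N$ is normal at $x$. Since it is a cone over $Z$, it is normal and irreducible after shrinking.

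Rounding does not change the $\bar g_a$. The rounded fibre cone is a quotient of the domain $H$ of the same dimension, so it equals $H$. By Lemma \ref{adm}, rounding therefore does not change $N$. Thus $N$ is the divisor of $s$ on $B$. Its complement is $U\times\bC^*$, so $B$ is normal.

We may assume $rK_U\sim0$. Then $rK_B$ is linearly equivalent to a multiple of the prime principal divisor $N$. Hence $B$ and $N$ are $\bQ$-Gorenstein. By inversion of adjunction \cite[Theorem 5.50]{KM}, applied repeatedly starting from $\Spec H$, both $N$ and its fibres over $Z$ are klt near $x$. Using the grading and shrinking again, they are klt everywhere.
\end{proof}

\begin{proposition}\label{semi}
Let $\cU\to S$ be a klt family over a smooth base. For $p\in\cU$, let $\inv(p)$ be the invariant at $p$ of the fibre through $p$. Then $\inv(p)\ge\inv(x)$ for all $p$ near a given point $x$.
\end{proposition}

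\begin{proof}
Apply Theorem \ref{known}(2) to the diagonal of $\cU\times_S\cU$. Near $x$, the volume is at least its value at $x$, and equality holds on a closed subvariety $W$.

Take an adapted Nash frame $(t,y,w)$ of the fibre at $x$, whose fibre cone has no derivation of negative degree, and extend $t,y$ to $\cU$. With coordinates $s$ on $S$, we get a frame $((s,t),y,w)$ of $\cU$. By Lemma \ref{normal} we may assume that it has normal Nash equations $g_a(s,t,y)$. Its restriction to the fibre is still adapted, by Lemma \ref{key}. We claim:
\begin{equation}\label{claim}
\begin{gathered}
\text{for $p\in W$ near $x$, we have $y(p)=0$, and $(t-t(p),y,w)$ is an adapted frame}\\
\text{of the fibre at $p$, for which the $g_a$ are normal equations.}
\end{gathered}
\end{equation}
Given this, the proposition follows from Lemmas \ref{indep} and \ref{lex}(2).

Let $\widetilde W\to W$ be a resolution. By properness, it suffices to prove \eqref{claim} for the images of points near a given $\zeta_0\in\widetilde W$ over $x$. Let $\zeta$ be coordinates at $\zeta_0$. Theorem \ref{known}(3) applies to $\cU\times_S\widetilde W$ with its tautological section, and gives ideals $\fa_\lambda$. The ideal of the section is $\fa_1$, so it contains $t'=t-t(\zeta)$. Choose $\tilde y_j\in\fa_{w_j}$ congruent to $y_j$ modulo $(\zeta)$.

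By flatness, the monomials $t'^\gamma b(\tilde y)$ of weight $<\lambda$ form a basis of the completion of $\cO/\fa_\lambda$ over $\bC[[\zeta]]$. So the weights $0$ for $\zeta$ and $1$ for $t'$ are admissible for the frame $((\zeta,t'),\tilde y,w)$, with filtration $\fa$. By Lemma \ref{key}, the same holds with $y$ in place of $\tilde y$, and $g_a$ has weight $\ge d_a$.

Thus $y_j\in\fa_{w_j}$, and $\gr_\fa$ equals $\cO_{\widetilde W}[t',y]/(\bar g_a)$ and is flat over $\cO_{\widetilde W}[t']$. These statements hold after completion at $\zeta_0$, and hence near $\zeta_0$, since $\gr_\fa$ is of finite type. Restricting to nearby fibres gives adapted frames with equations $g_a$, whose fibre cones form a flat family. The $J_\delta$ are then maps of vector bundles on $\widetilde W$. So they remain injective, with image complementary to $\Sigma_\delta$, near $\zeta_0$. This proves \eqref{claim}.
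\end{proof}

\begin{proposition}\label{centre}
Near a point $x$ of a klt variety $U$ there is a filtration $F$ as in Lemma \ref{rees} such that:
\begin{enumerate}
\item $Z$ is the set where $\inv$ equals $\inv(U,x)$, and the completion of $F$ at each $p\in Z$ is $F_p$;
\item $\inv(N,p)>\inv(U,x)$ for every $p\in N\setminus Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take an adapted Nash frame with normal Nash equations and klt fibre cone. Choose the coordinates $t$ and the weights $\nu$ by Lemma \ref{lex}(1), and let $F=F_\nu$. Write $t=(t_+,t_0)$ according to whether $\nu_i>0$ or $\nu_i=0$, so that $Z=\{t_+=0,\ y=0\}$.

We first show that the volume is constant on $Z$. Let $\zeta$ be the coordinates $t_0$ on the second factor of $U\times Z$. Give $\zeta$, $(t_+,t_0-\zeta)$ and $y$ the weights $0$, $\one$ and $w$. Since all $\nu_i\le1$, the $g_a$ have weight $\ge d_a$. Lemma \ref{rees} gives a klt family of cones $G_p$, $p\in Z$, with $G_x=G$. By flatness, $G_p$ is the graded ring of a filtration of $\cO_{U,p}$ with positive weights.

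The normalized volume of the grading of $G_p$ is determined by the Hilbert function and by the degree of a pluricanonical generator. It is therefore constant, equal to $\hvol(U,x)$. By Theorem \ref{known}(2), the local volume of $G_p$ is at least this number for $p$ near $x$. So $G_p$ is K-semistable, and $\hvol(U,p)=\hvol(U,x)$ by Theorem \ref{known}(1). Now (1) follows from \eqref{claim} and Lemmas \ref{indep} and \ref{lex}(2).

For (2), regard $(t,y,w)$ as a frame of $N$ at $x$. The $\bar g_a$ are normal equations for it, with coefficient data $\bar\cC$. A term of $g_a$ of $(\one,w)$-weight $d_a$ has $(\nu,w)$-weight $d_a$, so it occurs in $\bar g_a$. Hence the filtration of $N$ with weights $(\one,w)$ has graded ring $G$, and the frame is adapted by Theorem \ref{known}(1). By Lemma \ref{lex}(3), $\inv(N,x)=\inv(U,x)$. Proposition \ref{semi} and the proof of (1), applied to $N$, give the strict inequality for $p\notin Z$ near $x$. It extends to all of $N\setminus Z$ by the contracting $\bC^*$-action, after shrinking $Z$.
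\end{proof}

\section{Resolution by weighted blow-ups}\label{s4}

By an \emph{orbispace} we mean a separated analytic Deligne--Mumford stack $\cX$ with compact coarse space. Its charts are $[U/\Gamma]$, where $\Gamma$ is a finite group acting effectively. We require $U$ to be klt and locally algebraic, and we compute $\inv$ on $U$. A finite collection of line bundles on $\cX$ is \emph{faithful} if every stabilizer acts faithfully on the sum of their fibres. All stabilizers are then abelian.

Let $F$ be a filtration on $\cX$ given locally by integer weights, with zero locus $Z$. Its \emph{weighted blow-up} \cite{ATW,Wl} is given over a chart by
$$[B^+/(\Gamma\times\bC^*)],\qquad B=\Spec\bigoplus_{k\in\mathbb Z}F^ks^{-k}.$$
Here $B^+$ is the open set where some element of positive degree is nonzero. The blow-up is an isomorphism away from $Z$. The preimage of $Z$ is the Cartier divisor $E=\{s=0\}$, and $-E$ is relatively ample. The pull-back of a faithful collection, together with $\cO(E)$, is again faithful.

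\begin{proof}[Proof of Theorem \ref{D}]
\emph{Step 1: making the charts smooth.} Start with $\cX=X$ and the empty collection of line bundles. Suppose that some chart is singular. By compactness and Propositions \ref{semi} and \ref{centre}, $\inv$ attains its minimum $\inv_0$ on a smooth closed substack. This consists of singular points, by Theorem \ref{known}(5). Let $Z$ be one of its finitely many components.

The filtrations of Proposition \ref{centre} glue along $Z$, because their completions are canonical. Cover $Z$ by finitely many charts, and choose one rounding for all the weights that occur. A generator of weight $\alpha$ in one chart is a combination of monomials of weight $\ge\alpha$ in any other, and this remains true after rounding. So the rounded filtrations glue too. Let $\cX'$ be their weighted blow-up.

Charts of $\cX'$ are given by the slices $U'=\{f=1\}\subset B$, where $f$ is a Nash generator of positive degree. The map $U'\times\bC^*\to B$ is \'etale, and so is $E\times\bC^*\to N$, where now $E=\{s=0\}\subset U'$. By Lemma \ref{rees} and inversion of adjunction, $U'$ is klt. It is locally algebraic by construction.

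We compare $U'$ with $N$ by deformation to the normal cone, as is done for embedded resolution in \cite{Br}. Consider the klt family
$$\{(u,\sigma,\lambda)\in U'\times\bC^2:\ s(u)=\lambda\sigma\}\longrightarrow\bC_\lambda .$$
Its fibre is $U'$ for $\lambda\ne0$, and $E\times\bC$ for $\lambda=0$. Let $u\in E$, with image $p\in N\setminus Z$. Propositions \ref{semi} and \ref{centre}(2) give
$$\inv(U',u)\ \ge\ \inv(E\times\bC,(u,0))\ =\ \inv(N,p)\ >\ \inv_0 .$$
So either the minimum of $\inv$ increases, or its locus loses a component. By \eqref{acc}, after finitely many steps all charts are smooth.

\emph{Step 2: removing the stabilizers.} This is a simple case of destackification \cite{Be}, for which we use the weights of Ito and Reid \cite{IR}. Let $\cX$ have smooth charts and a faithful collection $L_1,\dots,L_e$. Each stabilizer is thus a subgroup of $(\bC^*)^e$. Suppose that the maximal order of a stabilizer is greater than $1$. The locus where it is attained is smooth and closed, and the subgroup is constant on each component. Choose a component, and an element $g\ne1$ of its subgroup, of order $r$. The points whose stabilizer contains $g$ form a smooth closed substack. Let $Z$ be its component containing the chosen one.

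At a point of $Z$ with stabilizer $\Gamma$, choose coordinates $x_i$ diagonalizing $\Gamma$. Let $g$ act on $x_i$ by $\xi^{a_i}$, where $\xi=e^{2\pi\sqrt{-1}/r}$ and $0\le a_i<r$, and give $x_i$ the weight $a_i$. A function on which $g$ acts by $\xi^a$, with $0\le a<r$, has only terms of weight congruent to $a$ modulo $r$. It therefore has weight $\ge a$. So the filtration does not depend on the coordinates, and it is defined along all of $Z$.

Its blow-up has $B=\{(s,x')\}$ with $x_i=s^{a_i}x_i'$, where $\lambda\in\bC^*$ acts by $(\lambda^{-1}s,\lambda^{a_i}x'_i)$. The element $(g,\xi^{-1})$ fixes $x'$ and multiplies $s$ by $\xi$. We divide both $B$ and $\Gamma\times\bC^*$ by the cyclic group that it generates. This replaces $s$ by $s^r$, and gives an orbispace with smooth charts and the same coarse space. At a point with $x_i'\ne0$ and $a_i>0$, the new stabilizer has order at most
$$|\Gamma|\,a_i/r<|\Gamma| .$$
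Let $\chi_j$ be the character of $L_j$, and write $\chi_j(g)=\xi^{k_j}$. The common kernel of the characters $\chi_j\lambda^{k_j}$ and $\lambda^r$ is generated by $(g,\xi^{-1})$. The corresponding tensor products of the $L_j$ and powers of $\cO(E)$ therefore descend to a faithful collection. So either the maximal order decreases, or its locus loses a component. After finitely many steps we reach a manifold.

\emph{Step 3: coarse spaces.} Let $\pi:X'\to X''$ be the map of coarse spaces in one of these steps, and assume inductively that $X''$ is klt. If $Z$ has codimension one, which can happen only in Step 2, then $\pi$ is finite and bimeromorphic. It is then an isomorphism, and we omit it. Otherwise its exceptional locus is the image of $E$. This divisor is irreducible, since $Z$ is connected and $N$ is normal. It is $\bQ$-Cartier, and its negative is $\pi$-ample. Since $K_{X'}$ differs from $\pi^*K_{X''}$ by a multiple of it, $X'$ is $\bQ$-Gorenstein. Being locally a finite quotient of a klt space, $X'$ is klt \cite[Proposition 5.20]{KM}.

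Every centre consists of singular points or of points with nontrivial stabilizer. By induction, it lies over the singular locus of $X$. Finally, the construction is canonical up to discrete choices, so the connected group $\Aut^0(X)$ preserves each filtration and lifts.
\end{proof}

\section{Extremal K\"ahler metrics and the Mabuchi energy}\label{s5}

We follow \cite{BJT}. Let $(X,\omega)$ be a compact klt K\"ahler space of dimension $n$. Forms and potentials are pulled back without comment to an equivariant K\"ahler resolution $Y$. An element of $\Aut^0(X)$ is \emph{reduced} if it acts trivially on the Albanese torus of $Y$. Let $T$ be a compact torus of reduced automorphisms preserving $\omega$, with Lie algebra $\mathfrak t$.

Let $\cE$ be the space of $T$-invariant $\omega$-psh functions of finite energy, with the Darvas distance $d=d_1$. We write $\omega_\varphi=\omega+dd^c\varphi$, where $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and $m_\varphi$ for its moment map. A $T$-invariant smooth metric on $K_X$ defines an \emph{adapted measure} $\mu$, with smooth Ricci form $\rho$. Since $X$ is klt, $\mu$ has $L^p$ density on $Y$ for some $p>1$. For a closed $(1,1)$-form $\eta$, put
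$$\En(\varphi)=\frac1{n+1}\sum_{k=0}^n\int\varphi\,\omega_\varphi^k\omega^{n-k},\qquad
\En^\eta(\varphi)=\sum_{k=0}^{n-1}\int\varphi\,\eta\,\omega_\varphi^k\omega^{n-1-k},\qquad
\Ent_\mu(\varphi)=\int\log\frac{\omega_\varphi^n}{\mu}\,\omega_\varphi^n .$$
For an affine function $\ell$ on $\mathfrak t^*$, let $\En_\ell$ be the primitive of $\ell(m_\varphi)\,\omega_\varphi^n$ vanishing at $0$. For $g\in T_\bC$ write $g^*\omega=\omega_{\tau_g}$, with $\En(\tau_g)=0$. Then $\varphi\mapsto\tau_g+g^*\varphi$ is an isometric action on $\cE$. The \emph{relative Mabuchi energy} is
$$\Mab(\varphi)=\Ent_\mu(\varphi)-\Ent_\mu(0)-\En^\rho(\varphi)+\En_\ell(\varphi),$$
where $\ell$ is the unique affine function making $\Mab$ invariant under constants and under $T_\bC$. Its smooth critical points are the extremal metrics, with scalar curvature $S(\omega_\varphi)=\ell(m_\varphi)$. It is \emph{coercive} (modulo $T_\bC$) if
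$$\Mab(\varphi)\ge\delta\inf_gd(\varphi,\tau_g)-C\quad\text{whenever }\En(\varphi)=0,$$
for some $\delta>0$ and $C$. This depends only on the ray spanned by $[\omega]$. We use the following known facts.

\begin{enumerate}
\item[(F1)] \cite[\S1.2]{BJT} We have $d(\varphi,\psi)=\En(\varphi)+\En(\psi)-2\En(P(\varphi,\psi))$, where $P(\varphi,\psi)$ is the largest $\omega$-psh minorant of $\varphi$ and $\psi$. Also
$$\En(\varphi)-\En(\psi)\le\int(\varphi-\psi)\,\omega_\psi^n,\qquad\int|\varphi-\psi|\,\omega_\psi^n\le C_n\,d(\varphi,\psi).$$
For potentials in the ball of radius $r$ about $0$, both $\int|\varphi-\psi|\,\omega_{\varphi_1}\cdots\omega_{\varphi_n}$ and $|\int\varphi_1(\omega_\varphi^n-\omega_\psi^n)|$ are at most $C(n,r)\,d(\varphi,\psi)^{2^{-n}}$.

\item[(F2)] \cite{AJL}, \cite[\S3]{BJT} $\En_\ell$ is linear in $\ell$ and affine along geodesics. It is increasing and concave if $\ell\ge0$ on the moment polytope. Hence it is $d$-Lipschitz with constant $\sup|\ell|$. It is a linear combination of ordinary Monge--Amp\`ere energies on the $Y$-bundles over $\mathbb P^1$ associated with circles in $T$. So the Bedford--Taylor theorem on decreasing sequences applies to it, as it does to $\En$ and $\En^\eta$.

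\item[(F3)] \cite[Theorems 1.1 and 2.17]{BBEGZ} Elements of $\cE$ have zero Lelong numbers on $Y$. Entropy is lower semicontinuous under weak convergence of measures, and bounded subsets of $\cE$ with bounded entropy are relatively compact. If $\Ent_\mu(\varphi)<\infty$, the equations $\omega_{\varphi_k}^n=c_k\min(\omega_\varphi^n,k\mu)$, with normalizing constants $c_k\to1$, have bounded solutions \cite{EGZ}. By compactness and uniqueness these converge to $\varphi$, after adding constants, and $\Mab(\varphi_k)\to\Mab(\varphi)$.

\item[(F4)] \cite[Proposition 4.7]{PTT} The Mabuchi energy is convex along geodesics joining bounded potentials. By (F2), so is $\Mab$.

\item[(F5)] \cite{CC,He,DJL,HL} If $X$ is smooth, $T$ is a maximal torus of reduced automorphisms, and $\Mab$ is coercive, then $\Mab$ has a smooth critical point.
\end{enumerate}

Maximality in (F5) follows from coercivity. Indeed, if $T'\supset T$ is a torus of reduced automorphisms, then $T'_\bC$ changes $\Mab$ by a character, which is trivial because $\Mab$ is bounded below. So $T'_\bC/T_\bC$ is compact \cite[\S1.3]{BJT}, and $T'=T$.

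For $\xi\in\mathfrak t$, let $h_\xi$ be the derivative of $\tau_{\exp(tJ\xi)}$ at $t=0$. Up to a fixed factor, it is the Hamiltonian of $\xi$ with mean zero. The function $\tau_{\exp J\xi}$ is convex in $\xi$. For $\xi\ne0$, following the flow shows that $\tau_{\exp(tJ\xi)}/t\to\max h_\xi>0$ almost everywhere as $t\to\infty$. Hence, for every absolutely continuous finite measure $\sigma\ne0$,
\begin{equation}\label{proper}
\int\tau_{\exp J\xi}\,d\sigma\to+\infty\quad\text{as }|\xi|\to\infty .
\end{equation}
In particular $d(\tau_g,0)$ is a proper function of $g$, by (F1). As in \cite{DR}, coercivity can be tested on one of the sets
$$\cS_r=\{\varphi\in\cE:\ \En(\varphi)=0,\ \ d(\varphi,0)=r\le d(\varphi,\tau_g)\text{ for all }g\in T_\bC\}.$$

\begin{lemma}\label{sphere}
$\Mab$ is coercive if and only if $\inf_{\cS_r}\Mab>0$ for some $r>0$.
\end{lemma}

\begin{proof}
If $\Mab$ is coercive, any large $r$ will do. Conversely, let $\Mab\ge\kappa>0$ on $\cS_r$. By (F3) it suffices to consider bounded $\varphi$ with $\En(\varphi)=0$. Translating by $T_\bC$, we may assume $d(\varphi,0)=\inf_gd(\varphi,\tau_g)$. If this distance exceeds $r$, the triangle inequality shows that the geodesic from $0$ to $\varphi$ meets $\cS_r$. Then (F4) gives $\Mab(\varphi)\ge\kappa\,d(\varphi,0)/r$. On the ball of radius $r$, $\Mab$ is bounded below by (F1) and (F2).
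\end{proof}

The same proof applies if the base point $0$ is replaced by any bounded potential of finite entropy, with $\Mab$ normalized to vanish there.

\section{Linear analysis on orbifolds}\label{s6}

In this section $X$ has quotient singularities, and ``smooth'' refers to the uniformizing charts without reflections. Let $\omega$ be an extremal orbifold metric. Let $T$ be a maximal torus of Hamiltonian isometries whose Lie algebra contains the Killing field $J\nabla S(\omega)$. The local potentials of $\omega$ are continuous and strictly psh on $X$. So $\omega$ differs from a K\"ahler form on the complex space $X$ by $dd^c$ of a continuous function \cite{Va}, and both may be averaged over $T$. We take $\omega$ as base point, and put $V=\int\omega^n$.

For manifolds, the coercivity of $\Mab$ is proved in \cite{BDL,He}, by a perturbation argument going back to \cite{BB}. We give a version of that argument which needs no regularity of geodesics. For a smooth positive $T$-invariant measure $\sigma$ of mass $V$, put $\mathbf F_\sigma(\varphi)=\int\varphi\,d\sigma-\En(\varphi)$. This functional is convex along geodesics.

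\begin{lemma}\label{slope}
Let $s\ge0$ and $\Phi=\Mab+s\mathbf F_\sigma$. Let $\omega_1=\omega_{u_1}$ be a smooth $T$-invariant K\"ahler metric, and let
$$Q=\ell(m_{u_1})-S(\omega_1)+s(\sigma/\omega_1^n-1).$$
Then $\Phi(\varphi)\ge\Phi(u_1)-C_n\sup|Q|\;d(\varphi,u_1)$ for all $\varphi\in\cE$.
\end{lemma}

\begin{proof}
Let $u_1+u\in\cE$ be bounded. With the functionals on the right based at $\omega_1$, the cocycle formula reads
$$\Phi(u_1+u)-\Phi(u_1)=\Ent_{\omega_1^n}(u)-\En^{\Ric\omega_1}(u)+\En_\ell(u)+s\mathbf F_\sigma(u).$$
Apply concavity to the positive forms $C\omega_1\pm\Ric\omega_1$ and the positive weights $C\pm\ell$. It follows that the last three terms differ from their linearization $\int uQ\,\omega_1^n$ by at most
$$C\int u\,(\omega_1^n-\omega_{u_1+u}^n)\le C\,\kappa\sup|u|,$$
where $\kappa$ is the total variation of $\omega_1^n-\omega^n_{u_1+u}$. By Pinsker's inequality, the entropy is at least $\kappa^2/2V$. Minimizing over $\kappa$ gives
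$$\Phi(u_1+u)-\Phi(u_1)\ge\int uQ\,\omega_1^n-C'\sup|u|^2 .$$
Suppose that $\varphi$ is bounded, and let $u_1+u^t$, $0\le t\le1$, be the geodesic from $u_1$ to $\varphi$. Then $\sup|u^t|=O(t)$, and $\int|u^t|\,\omega_1^n\le C_nt\,d(\varphi,u_1)$ by (F1). Divide by $t$, use convexity, and let $t\to0$. The general case follows from (F3).
\end{proof}

\begin{proposition}\label{orb}
The relative Mabuchi energy of an extremal orbifold is coercive.
\end{proposition}

\begin{proof}
By Lemma \ref{slope} with $s=0$, the potential $0$ minimizes $\Mab$. Let $\varphi$ be another minimizer. Call a $T$-invariant measure of mass $V$ \emph{balanced} if every $h_\xi$ has integral zero against it. Minimize the function in \eqref{proper} with $\sigma=\omega_\varphi^n$, and translate $\varphi$ by the inverse of the minimizing element of $T_\bC$. We may thus assume that $\omega_\varphi^n$ is balanced.

The linearization of $\ell(m_u)-S(\omega_u)$ at $0$, on $T$-invariant functions, is a positive multiple $\mathbb L$ of the Lichnerowicz operator \cite[Chapter 4]{Sz}. It is elliptic and self-adjoint. By the maximality of $T$, its kernel is spanned by the constants and the $h_\xi$. So if $\sigma$ is smooth, positive and balanced, we can solve $\mathbb Lh=1-\sigma/\omega^n$. For $u_1=sh$ we then have $Q=O(s^2)$, and Lemma \ref{slope} gives
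$$\Mab(\varphi)+s\mathbf F_\sigma(\varphi)\ge\Mab(sh)+s\mathbf F_\sigma(sh)-O(s^2)\ge\Mab(\varphi)-O(s^2).$$
Hence $\int\varphi\,d\sigma\ge\En(\varphi)$.

Every balanced measure is a weak limit of such measures $\sigma$: mix it with a small multiple of $\omega^n$, smooth it, and correct by a small term $h_\xi\,\omega^n$. Since $\varphi$ is upper semicontinuous, we obtain $\int\varphi\,\omega_\varphi^n\ge\En(\varphi)$. But
$$\En(\varphi)-\int\varphi\,\omega_\varphi^n\ge\frac1{n+1}\int\varphi\,(\omega^n-\omega_\varphi^n),$$
and the right side is positive unless $\varphi$ is constant. So the minimizers are exactly the functions $\tau_g+c$, and none lies in $\cS_1$. By (F3), $\inf_{\cS_1}\Mab>0$, and Lemma \ref{sphere} applies.
\end{proof}

\section{Nonlinear analysis and the main theorem}\label{s7}

We return to the setting of \S\ref{s5}. When $X'$ is smooth, the next proposition is contained in Theorem \ref{A}, and we follow the strategy of its proof.

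\begin{proposition}\label{transfer}
Let $\pi:X'\to X$ be a $T$-equivariant elementary extraction with exceptional divisor $E$. If the relative Mabuchi energy of $[\omega]$ is coercive, then $\pi^*[\omega]-\varepsilon[E]$ is a K\"ahler class with coercive relative Mabuchi energy for all small $\varepsilon>0$.
\end{proposition}

\begin{proof}
We work on an equivariant resolution $Y$ of $X'$. Choose a $T$-invariant metric on the $\bQ$-line bundle $\cO(E)$, with curvature $\theta$, such that $\omega'=A\omega-\theta$ is K\"ahler on $X'$ for some $A>0$. Let $f=\log|s_E|^2\le0$, so that $dd^cf=[E]-\theta$. Write $K_{X'}=\pi^*K_X+bE$. Then $e^{-bf}\mu$ is an adapted measure on $X'$, with Ricci form $\rho-b\theta$.

By scaling, it suffices to treat the forms $\omega+\varepsilon\omega'$. Suppose that coercivity fails for $\omega_j=\omega+\varepsilon_j\omega'$, where $\varepsilon_j\searrow0$. A subscript $j$ refers to $\omega_j$. Fix $r$ with $\inf_{\cS_r}\Mab>0$. By Lemma \ref{sphere} there are $\varphi_j\in\cS_{r,j}$ with $\Mab_j(\varphi_j)\le1/j$. By (F1), $\int|\varphi_j|\,\omega^n$ is bounded, and hence so is $\sup\varphi_j$. We shall find $\varphi\in\cS_r$ with $\Mab(\varphi)\le0$, which is a contradiction.

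\emph{Step 1: an entropy bound.} For bounded $\omega_j$-psh $\psi$, integration by parts gives
\begin{equation}\label{ibp}
\En_j^{[E]}(\psi)=\En_j^\theta(\psi)+\int f\,(\omega_{j,\psi}^n-\omega_j^n).
\end{equation}
Consequently
\begin{equation}\label{chen}
\Mab_j(\psi)=\Ent_{\mu,j}(\psi)-\Ent_{\mu,j}(0)-\En_j^\rho(\psi)+b\,\En_j^{[E]}(\psi)+\En_{\ell_j,j}(\psi).
\end{equation}
Here $\En_j^{[E]}(\psi)$ is the integral of $\psi$ against a positive measure of mass $n\int_E\omega_j^{n-1}$. This mass tends to $0$, because $E$ is exceptional.

Apply \eqref{chen} to $\psi=\tau_{g,j}+c$ with $g=\exp J\xi$. These functions converge smoothly on $Y$ to $\tau_g+c$, and the left side vanishes. The last term is the $L^2(\omega_j^n)$ product of $\ell_j(m_j)$ and $h_{\xi,j}+c$. So these products converge to the corresponding ones on $X$, and $\ell_j\to\ell$.

Put $b_+=\max(b,0)$, $\hat\mu=e^{-b_+f}\mu$ and $\eta=\rho-b_+A\omega$. Then
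\begin{equation}\label{lower}
\Mab_j(\varphi_j)\ge\Ent_{\hat\mu,j}(\varphi_j)-\Ent_{\hat\mu,j}(0)-\En_j^\eta(\varphi_j)-b_+\En_j^{\omega'}(\varphi_j)+\En_{\ell_j,j}(\varphi_j)-o(1).
\end{equation}
For $b\ge0$ this is the definition of $\Mab_j$. For $b<0$ it follows from \eqref{chen}, the bound on $\sup\varphi_j$, and the approximation in (F3).

We have $\pm\eta\le C\omega\le C\omega_j$, so $\En_j^\eta(\varphi_j)$ is bounded by (F1). The term $\En_{\ell_j,j}(\varphi_j)$ is bounded by (F2). Since $\omega'\ge0$, the term $\En_j^{\omega'}(\varphi_j)$ is bounded above. Finally $\Ent_{\hat\mu,j}(0)\to\Ent_{\hat\mu}(0)$ by dominated convergence. Hence $\Ent_{\hat\mu,j}(\varphi_j)\le C$.

\emph{Step 2: convergence.} Passing to a subsequence, $\varphi_j\to\varphi$ in $L^1(Y)$, where $\varphi$ is $\omega$-psh. Put
$$u_{jk}=\max\Big(\big(\sup_{i\ge j}\varphi_i\big)^*,-k\Big),\qquad\psi_k=\max(\varphi,-k).$$
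The function $u_{jk}\ge\varphi_j$ is $\omega_j$-psh, and it decreases to $\psi_k$ as $j\to\infty$. Thus $\En(\psi_k)=\lim_j\En_j(u_{jk})\ge0$. So $\varphi\in\cE$, and $\psi_k\to\varphi$ in $\cE$.

Since $\varphi$ has zero Lelong numbers, the theorem of Demailly and Koll\'ar \cite{DK} shows that $e^{-\lambda\varphi_j}\to e^{-\lambda\varphi}$ in every $L^q(Y)$ with $q<\infty$, for each $\lambda>0$. The convergence then also holds in $L^1(\hat\mu)$. Let $V_j=\int\omega_j^n$. By (F1) and Jensen's inequality,
$$d_j(u_{jk},\varphi_j)\le\int(u_{jk}-\varphi_j)\,\omega_{j,\varphi_j}^n\le\frac1\lambda\Big(\Ent_{\hat\mu,j}(\varphi_j)+V_j\log\Big(\frac1{V_j}\int e^{\lambda(u_{jk}-\varphi_j)}d\hat\mu\Big)\Big).$$
Let $j\to\infty$, then $k\to\infty$, and then $\lambda\to\infty$. We obtain
\begin{equation}\label{close}
\lim_k\limsup_jd_j(u_{jk},\varphi_j)=0 .
\end{equation}

We claim that $\En_j(\varphi_j)$, $\En_j^\eta(\varphi_j)$, $\En_{\ell_j,j}(\varphi_j)$ and $d_j(\varphi_j,\tau_{g,j})$ converge to the corresponding quantities for $\varphi$, and that $\omega_{j,\varphi_j}^n\to\omega_\varphi^n$ weakly on $X$. By (F1) and (F2), all these are continuous for $d_j$ on bounded sets, uniformly in $j$. For the measures we test against smooth $\omega$-psh functions on $X$, which span a dense subspace of $C^0(X)$. By \eqref{close}, it is thus enough to prove the claim for $u_{jk}\searrow\psi_k$ with $k$ fixed. There it follows from the Bedford--Taylor theorem. For the distance we also use that $\tau_{g,j}\to\tau_g$ uniformly, and that $P_j(u_{jk},\tau_g)$ decreases to $P(\psi_k,\tau_g)$.

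In particular $\varphi\in\cS_r$, and $\Ent_{\hat\mu}(\varphi)\le\liminf\Ent_{\hat\mu,j}(\varphi_j)<\infty$.

\emph{Step 3: the remaining term.} Since $\omega'\ge0$, we have $\En_j^{\omega'}(\varphi_j)\le\En_j^{\omega'}(u_{jk})$, and the right side tends to $\En^{\omega'}(\psi_k)$. Formula \eqref{ibp} holds for $\omega$ as well, with left side zero. So
$$\En^{\omega'}(\psi_k)=A\,\En^\omega(\psi_k)+\int f\,(\omega_{\psi_k}^n-\omega^n).$$
We have $f\le0$, and $\omega^n_{\psi_k}=\omega_\varphi^n$ on $\{\varphi>-k\}$. Letting $k\to\infty$ therefore gives
$$\limsup_j\En_j^{\omega'}(\varphi_j)\le A\,\En^\omega(\varphi)+\int f\,(\omega_\varphi^n-\omega^n).$$
The integral is finite because $\varphi$ has finite entropy. Insert this in \eqref{lower}, and use the identities
$$\Ent_{\hat\mu}(\psi)=\Ent_\mu(\psi)+b_+\int f\,\omega_\psi^n,\qquad\eta+b_+A\omega=\rho .$$
We get $0\ge\liminf\Mab_j(\varphi_j)\ge\Mab(\varphi)$, as required.
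\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $(X,\omega_X)$ be a compact klt K\"ahler space whose relative Mabuchi energy is coercive modulo $T_\bC$. Let $\pi:\widehat X=X_l\to\dots\to X_0=X$ be any sequence of $T$-equivariant elementary extractions with $\widehat X$ smooth. Such a sequence exists if $X$ is locally algebraic, and it can be chosen to be an isomorphism over the smooth locus. Let $E_i$ be the pull-back to $\widehat X$ of the exceptional divisor of $X_i\to X_{i-1}$. Then
$$\pi^*[\omega_X]-\sum_{i=1}^l\varepsilon_i[E_i]$$
contains an extremal metric whenever $1\gg\varepsilon_1\gg\dots\gg\varepsilon_l>0$. This metric is cscK if $T$ is trivial.
\end{theorem}

\begin{proof}
The sequence exists by Theorem \ref{D}. Applying Proposition \ref{transfer} $l$ times, we find that the stated class is K\"ahler and has coercive relative Mabuchi energy. By (F5) and the remark after it, the class contains a metric with $S=\ell(m)$. If $T$ is trivial, then $\ell$ is constant.
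\end{proof}

This establishes Theorem \ref{B}. Quotient singularities are klt and locally algebraic, so Corollary \ref{C} follows from Theorem \ref{main} and Proposition \ref{orb}.

\end{document}
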